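\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fq}{\mathfrak q}
\newcommand{\tX}{{\widetilde X}}
\newcommand{\hG}{\widehat\Gamma}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\re}{Re}

\newtheorem{prop}{Proposition}
\numberwithin{prop}{section}
\numberwithin{equation}{section}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\title{Rationality of cubic threefolds over nonclosed fields}
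\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which cubic threefolds, other than cones, are rational over a given field of characteristic zero: they are those to which one of six classical constructions applies. The main obstruction comes from the Stokes filtration of the quantum connection, and it sees which classes in numerical $K$-theory are defined over the ground field.
\end{abstract}

\maketitle

\section{Introduction}

A smooth cubic threefold is irrational \cite{CG}. A singular one that is not a cone is rational over an algebraically closed field, by projection from a singular point. Over a nonclosed field $k$, the Galois group may move every singular point, and rationality becomes an arithmetic question. Brooke \cite[Thm.~1.2]{Brooke} answered it for cubics that contain a plane and have isolated singularities, all lying on that plane: such a cubic is rational exactly when it has a $k$-rational node or a $k$-line missing the plane. In characteristic zero, we remove both the plane and the conditions on the singularities.

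\begin{theo}\label{theo:main}
Let $Y\subset\bP^4$ be a geometrically integral cubic threefold over a field $k$ of characteristic zero, and suppose $Y$ is not a cone. Then $Y$ is rational over $k$ if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $Y$ has a singular $k$-point;
\item[(b)] $Y$ contains a line and a plane that are disjoint and defined over $k$;
\item[(c)] $Y$ has a singular closed point of degree $3$ and contains a curve over $k$ of degree prime to $3$;
\item[(d)] $Y$ is singular along a Galois-stable set of five points spanning $\bP^4$;
\item[(e)] $Y$ is defined by the determinant of a $3\times3$ matrix of linear forms over $k$;
\item[(f)] $Y$ is the image of $\bP^3_k$ under the quadrics through a Galois-stable set of five points in general position.
\end{enumerate}
\end{theo}

Brooke's cubics are birational to smooth intersections of two quadrics. Their rationality criterion, which we use, is due to Hassett--Tschinkel \cite{HT} and Benoist--Wittenberg \cite{BW2}. Cheltsov, Tschinkel and Zhang \cite{CTZ} decided rationality for several types of singular real cubics. They left open, among others, cubics with two conjugate $A_4$ points, with four nodes in general position, with three planes, and with a singular conic. The last type includes the threefolds $x^2+y^2+z^2=u\,p(u)$ of Colliot-Th\'el\`ene and Pirutka \cite{CTP} with $p$ a positive quadratic polynomial. Benoist and Pirutka \cite{BP} found irrational examples of this form over a nonarchimedean real closed field, and left the question over $\bR$ open. Theorem~\ref{theo:main} decides all of these cases.

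\begin{coro}\label{coro:real}
A real cubic threefold as in Theorem~\ref{theo:main} is rational if and only if it satisfies \textup{(a)}, \textup{(b)} or \textup{(e)}. Over any field of characteristic zero, the threefold $q(x,y,z)=f(u)$ is irrational whenever $q$ is an anisotropic quadratic form and $f$ is a separable cubic polynomial.
\end{coro}

In many of these cases the intermediate Jacobian gives no obstruction, so we need another. Let $G=\Gal(\bar k/k)$. For a smooth projective $k$-variety $X$, let $K(X)$ be the numerical Grothendieck group of $\bar X=X_{\bar k}$. We equip it with its $G$-action, its Euler form $\chi$, and the subgroup $K_k(X)$ of classes coming from $K_0(X)$. An \emph{admissible filtration} is a semiorthogonal decomposition compatible with these data (see Section~\ref{sect:lattices}).

\begin{theo}\label{theo:stokes}
Let $X$ be a smooth projective threefold that is rational over a subfield $k\subset\bC$. Then $K(X)$ has an admissible filtration, each piece of which is of one of two types:
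\begin{enumerate}
\item[(i)] \emph{point type}: the piece has a $\chi$-orthonormal basis permuted transitively by $G$, and $K_k$ has index at most $2$ in the invariants;
\item[(ii)] \emph{curve type}: the piece is isomorphic to $K(Z)$ for a smooth projective integral $k$-curve $Z$ whose geometric components have positive genus.
\end{enumerate}
The genera of all these components are the dimensions of the indecomposable factors of the principally polarized intermediate Jacobian of $X_\bC$.
\end{theo}

This refines, for threefolds, the theory of atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} and its equivariant form \cite{CKK}. Like those, it rests on Iritani's formal blowup theorem \cite{Iri}. The additional information is the lattice $K_k(X)$, which can only be reached analytically. Iritani \cite{IriICM} conjectured that his decomposition lifts analytically, through a Riemann--Hilbert problem, to Orlov's decomposition. We prove the part of this that we need. The computation for contracted curves is a version of one by Shen and Shoemaker \cite{SS}. Canonical decompositions for surfaces are constructed in \cite{ESS}.

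Two cases are not treated. Cones lead to the rationality problem for products of a cubic surface with $\bP^1$. Positive odd characteristic, which Brooke's theorem allows, is excluded by our use of weak factorization and of complex analysis.

Section~\ref{sect:constructions} gives the rationality constructions. Section~\ref{sect:stokes} proves Theorem~\ref{theo:stokes}, and Section~\ref{sect:irrational} derives irrationality criteria from it. Section~\ref{sect:plane} treats cubics containing a plane, and Section~\ref{sect:rest} completes the proof of Theorem~\ref{theo:main}.

\section{Rationality constructions}\label{sect:constructions}

From now on $Y$ is as in Theorem~\ref{theo:main}, and (a)--(f) refer to its conditions. A line through two singular points lies in $Y$, and a line through three lies in the singular locus. If $Y$ is singular along a surface, then that surface is a single plane, because a general plane section of $Y$ has at most one singular point. In that case (a) holds.

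\subsection{Three conjugate singular points}\label{sect:triple}

Suppose (a) fails and $Y$ has a singular point of degree $3$, with residue field $A$. The three geometric points span a plane $\Pi$. If $\Pi\subset Y$, the singular locus along $\Pi$ is cut out by two conics through these points. It then has a $k$-point: either the fourth point of intersection, or a point on a common component, by Springer's theorem. So $\Pi\not\subset Y$, and $Y$ has an equation
\begin{equation}\label{eq:triple}
x_1x_2x_3+q_1x_1+q_2x_2+q_3x_3+f=0.
\end{equation}
Here $\Pi=\{s=t=0\}$, the $x_i$ are conjugate linear forms, the $q_i$ are conjugate quadratic forms in $s,t$, and $f\in k[s,t]$ is cubic. Put
\[
D=f^2+4q_1q_2q_3 .
\]
Over a root of $D$ at which no $q_i$ vanishes, the fiber of $(s:t)$ is singular at $x_i=-f/2q_i$. This point is singular on $Y$ if the root is multiple. It follows that $D\neq0$. Since $D$ is the hyperdeterminant of \eqref{eq:triple}, the generic fiber closes up in the Weil restriction $R_{A/k}\bP^1$ to a smooth sextic del Pezzo surface $T$ over $k(\bP^1)$. It has a point of degree $3$ at infinity.

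\begin{lemm}\label{lemm:triple}
The following are equivalent: $Y$ contains a curve of degree prime to $3$; $T$ has a zero-cycle of degree prime to $3$; $T$ is rational.
\end{lemm}
\begin{proof}
Every closed point of the triangle $Y\cap\Pi$ has degree divisible by $3$. Hence the degree of an integral curve not contained in $\Pi$ is congruent modulo $3$ to its degree over $\bP^1$. A sextic del Pezzo surface with a zero-cycle of degree one has a rational point \cite{Coray} and is then rational \cite{Manin}.
\end{proof}

\subsection{The six constructions}

\begin{prop}\label{prop:sufficient}
Each of the conditions \textup{(a)--(f)} implies that $Y$ is rational.
\end{prop}
\begin{proof}
In case (a), project from the point, which has multiplicity two. Now assume (a) fails.

In case (b), the line through general points of the given line and plane meets $Y$ in a unique third point, so $Y$ is birational to $\bP^1\times\bP^2$. Case (c) follows from Lemma~\ref{lemm:triple}, and case (f) is clear.

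In case (d), take the five points as coordinate points. The equation involves only squarefree monomials, so the standard Cremona involution, which descends to $k$, maps $Y$ birationally to a quadric. This quadric contains the five points. It is smooth at each, since no coordinate divides the equation of $Y$. By Springer's theorem it has a smooth $k$-point.

In case (e), the kernel of the matrix gives a map $Y\dashrightarrow\bP^2$ with linear fibers. If it is dominant, $Y$ is rational. Otherwise $Y$ is swept out by planes. A general hyperplane section then has infinitely many lines and is not a cone, so it is not normal. This implies (a).
\end{proof}

\section{Stokes filtrations}\label{sect:stokes}

In this section $k\subset\bC$, and $X$ is a smooth projective $k$-variety that is either a geometrically rational threefold or of dimension at most one. The Chern character identifies $K(X)\otimes\bC$ with the even cohomology $H(X)$ of $X_\bC$.

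\subsection{Admissible filtrations}\label{sect:lattices}

For a subspace $U$ of $K(X)\otimes\bC$, put $U^\perp=\{w:\chi(U,w)=0\}$ and ${}^\perp U=\{w:\chi(w,U)=0\}$. Call $U$ \emph{admissible} if it is $G$-stable and
\[
\Lambda=(\Lambda\cap U)\oplus(\Lambda\cap U^\perp)=(\Lambda\cap U)\oplus(\Lambda\cap{}^\perp U)
\]
for both $\Lambda=K(X)$ and $\Lambda=K_k(X)$. An admissible subcategory of $D^b(X)$ gives an example. We use three formal properties.
\begin{enumerate}
\item If $U$ is admissible, then so are $U^\perp$ and ${}^\perp U$. Indeed, the Serre functor preserves both lattices and carries ${}^\perp U$ to $U^\perp$.
\item If $U$ and $W$ are admissible and $\chi(W,U)=0$, then $U+W$ is admissible, as one sees by projecting twice.
\item If $U\subset W$ are admissible, then so are $W\cap U^\perp$ and $W\cap{}^\perp U$, by (1) and (2). Both map isomorphically to $W/U$, and they induce on it the same form and the same two lattices.
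\end{enumerate}
We call $W/U$, with this structure and its $G$-action, a \emph{piece}. A subspace between $U$ and $W$ is admissible if and only if its image in $W/U$ is. A filtration is \emph{admissible} if all its steps are. It then splits $K(X)$ and $K_k(X)$ as direct sums of its pieces.

\subsection{The quantum connection}

We only use $G$-invariant parameters. Write $\tau\in H(X)^G$ as $\tau_0+\tau_2+\tau'$, where $\tau'$ has degree at least four. For $v\in H(X)^G$, big quantum multiplication by $v$ is a series
\[
v\star_\tau=\sum_{d,m}N_{d,m}(v)\,e^{\tau_2\cdot d}(\tau')^m
\]
of endomorphisms of $H(X)$. Here $d$ runs over curve classes, regarded as linear forms on $H^2(X)^G$. These endomorphisms commute with $G$, since Gromov--Witten invariants are defined algebraically.

Fix an ample divisor $\omega$ over $k$. Call $X$ \emph{convergent} if $\|N_{d,m}\|\le C^{\omega\cdot d+1}$ for some $C$. In that case, let $\cM_X\subset H(X)^G$ be the interior of the domain of absolute convergence. It is stable under subtracting positive multiples of $\omega$, and a large multiple moves any compact set into it. Hence it is connected.

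\begin{lemm}\label{lemm:domain}
Let $\pi\colon X\to S$ be a morphism to a projective $k$-variety such that $-K_X$ is $\pi$-ample, and let $\eta$ be the pullback of an ample divisor. Let $\tau^\circ\in H(X)^G$, and assume $\tau^\circ\in H^2(X)$ unless $\pi$ is the identity. Then $X$ is convergent if and only if the product at $\tau^\circ+t+\eta\log Q$, as a power series in $(Q,t)$, converges near the origin. In that case these points lie in $\cM_X$ for small $t$ and small $Q\ne0$.
\end{lemm}
\begin{proof}
By the dimension axiom, a nonzero term has $|m|\le c_1\cdot d\le2|m|$ up to a bounded error. As $c_1+a\eta$ is ample for large $a$, the numbers $\omega\cdot d+1$ and $\eta\cdot d+|m|+1$ are bounded by constant multiples of each other. So the coefficient of $Q^n(\tau')^m$ is a Laurent polynomial in $e^{\tau_2}$ of degree $O(n+|m|+1)$. If $\eta$ is ample, the coefficient of $Q^n$ is a Laurent polynomial in $e^{\tau_2}$ and $\tau'$ of degree $O(n+1)$. Finally, the coefficients of a Laurent polynomial and its supremum on a fixed polydisc bound each other, up to a factor exponential in the degree.
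\end{proof}

Suppose $X$ is convergent. The quantum connection on $\cM_X\times\bC^*$ is
\[
\nabla_v=\partial_v+z^{-1}v\star_\tau,\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}\Eu\star_\tau+\mu,
\]
where $\Eu$ is the Euler field and $\mu=(\deg-\dim X)/2$. Following \cite{Iri09,GGI}, attach to $F\in K(X)\otimes\bC$ the flat section $s_F(\tau,z)$ asymptotic to
\[
e^{-\tau/z}z^{-\mu}z^{c_1}\hG_X\Ch(F),\qquad \Ch=\textstyle\sum_j(2\pi i)^j\ch_j,
\]
in the large radius limit. Its defining series converges on $\cM_X$, because it solves an equation with a single regular singularity on each disc $\{\tau+\omega\log Q\}$. The Poincar\'e pairing satisfies
\begin{equation}\label{eq:pairing}
\bigl(s_F(\tau,e^{-\pi i}z),s_{F'}(\tau,z)\bigr)=(2\pi)^{\dim X}\chi(F,F').
\end{equation}

Let $\cM_X^\circ$ be the locus where $\Eu\star_\tau$ has the greatest number of distinct eigenvalues $u$. It is the complement of a proper analytic subset, so it is connected. Call $\theta\in\bR$ \emph{separating} at $\tau$ if the numbers $\re(ue^{-i\theta})$ are distinct. The \emph{Stokes filtration} at $(\tau,\theta)$ is the increasing filtration of $K(X)\otimes\bC$ by the growth rate
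\[
\limsup_{\rho\to0}\rho\log\|s_F(\tau,\rho e^{i\theta})\|.
\]

\begin{lemm}\label{lemm:independent}
If the Stokes filtration is admissible for one $\tau\in\cM_X^\circ$ and one separating $\theta$, then it is admissible for all of them, with the same pieces up to isomorphism and order. As representations of $G$ over $\bC$, the pieces are the generalized eigenspaces of $\Eu\star_\tau$.
\end{lemm}
\begin{proof}
Apply the splitting lemma for irregular singularities \cite[Ch.~7]{Balser} to each isotypic component. It gives a decomposition $K(X)\otimes\bC=\bigoplus A_u$, where $A_u$ is isomorphic as a representation to the generalized eigenspace of $u$. Nonzero sections from $A_u$ have norm $|e^{-u/z}|e^{o(1/|z|)}$ on the sector $\theta\le\arg z\le\theta+\pi$. By \eqref{eq:pairing}, $\chi(A_u,A_v)=0$ when $u$ precedes $v$ in the filtration at $\theta$. So if that filtration is admissible, the $A_u$ are admissible and are its pieces.

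At any separating $\theta'\in[\theta,\theta+\pi]$, the steps are sums of the $A_u$, hence admissible. The form on a piece at $\theta'$ is a Schur complement in a block triangular matrix, so it equals the diagonal block $\chi|_{A_u}$. The same argument works on $[\theta-\pi,\theta]$. This proves independence of $\theta$.

By Gronwall's inequality, replacing $\tau$ by a nearby $\tau_1$ changes each growth rate by $O(|\tau-\tau_1|)$. The rates lie in the set $\{-\re(ue^{-i\theta})\}$, so the filtration is locally constant on $\cM_X^\circ$.
\end{proof}

Call $X$ \emph{good} if it is convergent and its Stokes filtration is admissible. Write $\At(X)$ for the multiset of pieces.

\begin{lemm}\label{lemm:base}
The variety $\bP^3$ is good, as is every smooth projective integral $Z$ of dimension at most one. All their pieces are of point type, except that $\At(Z)=\{K(Z)\}$ when $Z$ has components of positive genus.
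\end{lemm}
\begin{proof}
The variety $\bP^3$ is convergent \cite{Iri07}. Its Stokes filtration is spanned by a mutation of Beilinson's collection \cite[\S5]{GGI}. For a closed point or a curve of positive genus there is only one eigenvalue. For a conic over a finite extension of $k$ there are two. When $\tau$ is real and $\theta=0$, the first step is then spanned by the structure sheaves of the components \cite[\S5]{GGI}. This step is admissible. In the quotient, $K_k$ has index $1$ or $2$ in the invariants, according as the conic is split or not.
\end{proof}

\subsection{A Riemann--Hilbert problem}

Consider a formal flat connection $d+z^{-1}\Omega$ in variables $t=(Q,t_1,\dots,t_n)$. Assume that $\Omega$ is independent of $z$, has a logarithmic pole along $Q=0$, and has nilpotent residue $N$ at the origin. There is a unique power series $L(t,z)$ in $t$, with coefficients polynomial in $z^{-1}$, such that $L(0,z)=1$ and $LQ^{-N/z}$ is flat. It has the form $L=1+z^{-1}\ell(t)+O(z^{-2})$, and $\Omega=N\,dQ/Q-d\ell$. Thus $\Omega$ converges if $L$ converges for large $|z|$.

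\begin{lemm}\label{lemm:type}
Suppose $\Omega$ converges, and let $\delta>0$. For $t$ in a small polydisc, $L^{\pm1}$ is holomorphic for $z\neq0$ and is $O(e^{\delta/|z|})$, uniformly in $t$.
\end{lemm}
\begin{proof}
Contract $\Omega$ with the radial vector field and write the result as $N+\sum_{j\ge1}A_j(t)$, with $A_j$ homogeneous of degree $j$. On a small polydisc, $\|A_j\|\le\epsilon^j$. The homogeneous parts of $L$ satisfy
\[
(m+z^{-1}\operatorname{ad}N)L_m=-z^{-1}\textstyle\sum_{j\ge1}A_jL_{m-j}.
\]
Since $\operatorname{ad}N$ is nilpotent, there are constants $C$ and $e$, independent of $\epsilon$, such that $\|z^{-1}(m+z^{-1}\operatorname{ad}N)^{-1}\|\le(1+C/(m|z|))^e$. By induction,
\[
\|L_m\|\le(2\epsilon)^m\prod_{j=1}^m\Bigl(1+\frac C{j|z|}\Bigr)^e .
\]
The binomial series now gives $\sum\|L_m\|\le(1-(2\epsilon)^{1/e})^{-e(1+C/|z|)}$. Take $\epsilon$ small. The inverse satisfies the transposed recursion.
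\end{proof}

Let $S_+$ and $S_-$ be sectors at $z=0$ slightly wider than the upper and lower half-planes.

\begin{prop}\label{prop:rh}
Let $\Omega$ and $\Omega'$ be two such connections, related by an isomorphism $\Psi(t,z)$ that is a formal power series in $t$ and $z$. Suppose there are holomorphic matrices $\Phi_\pm(z)$ on $S_\pm$, asymptotic to $\Psi(0,z)$, such that $\Phi_+-\Phi_-=O(e^{-c/|z|})$ on $S_+\cap S_-$ for some $c>0$. Then $\Omega$ converges if and only if $\Omega'$ does. In that case, for small $t$, the matrix $L'\Phi_+L^{-1}$ and its inverse are bounded as $z\to0$ along any ray in the open upper half-plane.
\end{prop}
\begin{proof}
The hypotheses are symmetric, so assume $\Omega'$ converges. The series $\Psi L$ and $L'\Psi(0,z)$ satisfy the same recursion and agree at $t=0$, so they are equal. Hence each Taylor coefficient in $t$ of $L'\Phi_\pm L^{-1}$ is asymptotic to the corresponding coefficient of $\Psi$. In particular it is bounded near $z=0$.

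Let $\Sigma$ be a small circle about $z=0$ together with its real diameter. Put $J_\pm=\Phi_\pm^{-1}L'\Phi_\pm$. Define a formal series $n$ in $t$ by $n=J_\pm L^{-1}$ on the two half-discs and $n=L^{-1}$ outside the circle. Its coefficients are bounded and holomorphic off $\Sigma$, and $n=1$ at $z=\infty$. Its boundary values satisfy $n_+=(1+w)n_-$, where $1+w$ is $J_\pm$ on the half-circles and $J_+J_-^{-1}$ on the diameter.

By Lemma~\ref{lemm:type} with $2\delta<c$, we have $w=O(e^{(2\delta-c)/|z|})$ on the diameter. So $w$ is a holomorphic function of $t$ with values in $L^\infty(\Sigma)$, and it vanishes at $t=0$. Cauchy's formula, applied to each coefficient, gives
\[
n(z)=1+\frac1{2\pi i}\int_\Sigma\frac{w(\zeta)n_-(\zeta)}{\zeta-z}\,d\zeta,
\qquad n_-=1+\mathcal C_-(wn_-).
\]
The Cauchy operator $\mathcal C_-$ is bounded on $L^2(\Sigma)$. For small $t$, the second equation therefore has a unique solution in $L^2(\Sigma)$, holomorphic in $t$, and $n_-$ is its Taylor series. By the first equation $n$ converges, so $L$ and $\Omega$ converge. Since $w$ is exponentially small at the origin, the same formula shows that $n$ is bounded along nonreal rays. The bound for the inverse follows by symmetry.
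\end{proof}

\subsection{Blowups}

Let $\varphi\colon\tX\to X$ be the blowup of a threefold along a smooth integral subscheme $\iota\colon Z\to X$ of codimension $r\in\{2,3\}$, with normal bundle $\cN$. Let $j\colon E\to\tX$ be the exceptional divisor and $p\colon E\to Z$ its projection. Give a curve class $d$ the Novikov weight $Q^{\omega\cdot d}$ on $X$, the weight $Q^{\varphi^*\omega\cdot d}\fq^{-E\cdot d}$ on $\tX$, and the weight $Q^{\omega\cdot d}\fq^{-c_1(\cN)\cdot d}$ on $Z$.

We use the following form of Iritani's theorem \cite[Thm.~5.18]{Iri}, restated in \cite[\S2]{IriNotes}. There is an invertible formal change of variables $\tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{r-2})$. There is also an isomorphism $\Psi$ from the quantum connection of $\tX$ at $\tilde\tau$ to the direct sum of those of $X$ at $\tau$ and of $Z$ at each $\varsigma_i$. These are homogeneous power series in $Q,\tilde\tau,z$, with coefficients Laurent polynomials in a root of $\fq$. At $Q=\tilde\tau=0$ they satisfy:
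\begin{itemize}
\item $\tau=O(\fq^{-1})$ has degree at least four, and $\Psi_X=\varphi_*+O(\fq^{-1})$;
\item if $r=3$, then $\varsigma_i=\pm2\sqrt{-\fq}$;
\item if $r=2$, then $\varsigma_0=-\fq+\pi i\,c_1(\cN)$, and $\Psi_Z(\varphi^*\alpha+j_*p^*\xi)=c\,\xi+O(\fq^{-1})$ for a constant $c\neq0$.
\end{itemize}
The decomposition is reconstructed by Birkhoff factorization from the connections of $X$ and $Z$ and from its value at $Q=\tilde\tau=0$. That value is expressed through pullbacks, pushforwards and Chern classes \cite[\S3]{IriNotes}. So the decomposition is $G$-equivariant, and it restricts to invariant parameters.

The center $\bar Z$ may be disconnected; see \cite[\S4.2]{KKPY} and \cite[Thm.~5.2]{Fay}. One can also blow up its components in turn, with one variable $\fq$ for each. The reconstruction shows that the coefficients are Laurent polynomials in these variables, which may then be set equal.

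We first compute the flat sections $s_F^0$ of $\tX$ at $Q=\tilde\tau=0$. Only lines in the fibers of $p$ contribute to the product there: multiples of the line class have virtual dimension greater than $\dim E\times_ZE$ for two marked points. Two points determine a line, so
\[
E\star\alpha=E\alpha-\fq\,j_*p^*p_*j^*\alpha .
\]
Put $y=\fq z^{1-r}$. By homogeneity, $s^0_F=z^{-\mu}z^{\varphi^*c_1(X)}\sigma_F(y)$. Here $\sigma_F$ is the solution of $y\sigma'=E\star\sigma$, with $\fq$ replaced by $y$, that is asymptotic to $y^E\hG_\tX\Ch F$ as $y\to0$.

\begin{lemm}\label{lemm:mellin}
Let $y\to\infty$ with $\arg y=-\pi$.
\begin{enumerate}
\item[(i)] For $F\in K(X)$, we have $\sigma_{\varphi^*F}=\varphi^*(\hG_X\Ch F)+O(|y|^{-1/2})$.
\item[(ii)] For $F=j_*(p^*F'\otimes\cO(E))$, the solution $\sigma_F$ decays faster than any power of $y$.
\item[(iii)] If $r=2$ in \textup{(ii)}, then $\sigma_F=j_*p^*\xi+\varphi^*\beta$, where $\beta=O(|e^y|)$ and
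$\xi=2\pi i\,e^y(e^{\pi i}y)^{c_1(\cN)}\hG_Z\Ch F'$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\delta_1,\dots,\delta_r$ be the Chern roots of $\cN$, and put
\[
R(x)=\Gamma(1+x)\prod_i\frac{\Gamma(1+\delta_i-x)}{\Gamma(1+\delta_i)} .
\]
The formula for the Chern classes of a blowup gives $\hG_\tX=R(E)\varphi^*\hG_X$, where $R(E)$ means $1+j_*((R(E)-1)/E)$. For $\xi\in H(Z)$, and $\kappa(x)$ equal to $1$ or to $e^{2\pi ix}-1$, put
\[
I_\kappa(\xi)=\frac1{2\pi i}\int_{\re x=-1/2}j_*\Bigl(\frac{y^x\kappa(x)R(x)}{x(E-x)}\,p^*\xi\Bigr)dx .
\]
By Stirling's formula this converges for $\arg y$ near $-\pi$. We have
\[
p_*\frac{E}{E-x}=\frac x{\prod_i(\delta_i-x)},\qquad \frac{R(x+1)}{x+1}=\frac{R(x)}{\prod_i(\delta_i-x)}.
\]
So applying $y\partial_y-E\star$ turns the integrand into $j_*p^*((g(x+1)-g(x))\xi)$, where $g(x)=y^x\kappa(x)R(x)/x$. By the residue theorem,
\[
(y\partial_y-E\star)I_\kappa(\xi)=\kappa(0)\,j_*p^*\xi .
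\]
Moving the contour to $\re x=1/2$ shows that, as $y\to0$,
\[
I_\kappa(\xi)=j_*\Bigl(\frac{y^E\kappa(E)R(E)-\kappa(0)}E\,p^*\xi\Bigr)+O(|y|^{1/2}).
\]
It follows that $\sigma_{\varphi^*F}=\varphi^*\alpha+I_1(\iota^*\alpha)$ with $\alpha=\hG_X\Ch F$, which gives (i). By Grothendieck--Riemann--Roch, the solution in (ii) is $I_\kappa(\iota^*\hG_X\cdot\Ch F')$ with $\kappa=e^{2\pi ix}-1$. This integrand has no poles with $\re x<0$, so moving the contour to the left gives (ii).

For (iii), use $j_*(E\,p^*\xi)=j_*p^*(c_1(\cN)\xi)-\varphi^*\iota_*\xi$. The solution has the stated shape with $\beta$ of degree at least four, and the differential equation becomes
\[
y\xi'=(y+c_1(\cN))\xi,\qquad y\beta'=-\iota_*\xi .
\]
On a curve, $R(c_1(\cN))\,\iota^*\hG_X=\hG_Z$, and $(e^{2\pi ix}-1)/x$ agrees with $2\pi i\,e^{\pi ix}$ to first order. The behavior at $y=0$ thus determines $\xi$ as stated. The bound on $\beta$ follows from (ii) by integration.
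\end{proof}

\begin{prop}\label{prop:blowup}
The threefold $X$ is good if and only if $\tX$ is. In that case $\At(\tX)$ is the union of $\At(X)$ and $r-1$ copies of $\At(Z)$.
\end{prop}
\begin{proof}
Set $\fq=e^{-\pi i}$; on $\tX$ this amounts to translating the parameter by $\pi iE$. Let $\Omega$ be the connection form of $\tX$ in the variables $t=(Q,\tilde\tau)$, and let $\Omega'$ be that of the direct sum. Their residues $N$ and $N'$ are given by cup product with $\omega$.

At $t=0$, each summand has a fundamental solution equal to $e^{-u/z}$ times a matrix that, with its inverse, grows polynomially. Here $u=0$ for $X$, while $u=1$ for $Z$ if $r=2$, and $u=\pm2$ for $Z$ if $r=3$. These numbers are real and distinct. By the Hukuhara--Turrittin theorem, $\Psi(0,z)$ is therefore the asymptotic expansion of unique flat isomorphisms $\Phi_\pm$ on $S_\pm$. Their difference is exponentially small. By uniqueness, they intertwine the flat endomorphisms $N/z$ and $N'/z$. So Proposition~\ref{prop:rh} applies.

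\emph{Convergence.} If $X$ is convergent, use $(Q,\tau,\varsigma_i)$ as coordinates. Then $\Omega'$ converges, and hence so does $\Omega$. Since $\Omega\cdot1=\varphi^*\omega\,dQ/Q+d\tilde\tau$, the change of variables converges as well. By Lemma~\ref{lemm:domain}, $\tX$ is convergent. The converse is proved in the same way, using $(Q,\tilde\tau)$ as coordinates.

\emph{Filtrations.} Assume both are convergent. Define an isomorphism
\[
\Theta\colon K(\tX)\otimes\bC\to\bigl(K(X)\oplus K(Z)^{r-1}\bigr)\otimes\bC
\]
by $\Phi_+s^0_F=s^0_{\Theta F}$. We have $s_F=LQ^{-N/z}s_F^0$, and likewise for the direct sum. So $L'\Phi_+L^{-1}$ carries $s_F$ to $s_{\Theta F}$. Take $t$ small and general, and take $\theta$ separating and close to $\pi/4$. By Proposition~\ref{prop:rh}, $\Theta$ carries the Stokes filtration of $\tX$ to that of the direct sum. The latter runs through the summands in order of decreasing $u$, and on each summand it is the Stokes filtration of $X$ or $Z$.

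Let $U_1$ be spanned by the classes in Lemma~\ref{lemm:mellin}(ii), and let $U_2=U_1+\varphi^*K(X)\otimes\bC$. By Orlov's theorem \cite{Orlov} over $k$, these subspaces are admissible. The pieces are $U_1\cong K(Z)$, then $U_2/U_1\cong K(X)$, and a second copy of $K(Z)$ if $r=3$. By Lemma~\ref{lemm:mellin} and a dimension count, $\Theta U_1$ is the summand with $u>0$, and $\Theta U_2$ is the sum of the summands with $u\ge0$.

It remains to identify $\Theta$ on these pieces. Let $z\to0$ along the positive real axis. By homogeneity $z^\mu\Psi_Xz^{-\mu}=\varphi_*+O(z)$, and the section of $X$ attached to $F$ is
\[
z^{-\mu}z^{c_1(X)}\bigl(\hG_X\Ch F+O(z)\bigr).
\]
Comparison with Lemma~\ref{lemm:mellin}(i) shows that $\Theta$ induces the identity of $K(X)$. If $r=2$, the section of $Z$ attached to $F''$ is
\[
z^{-\mu}z^{\iota^*c_1(X)}e^y(e^{-\pi i}y)^{c_1(\cN)}\hG_Z\Ch F''.
\]
Comparison with Lemma~\ref{lemm:mellin}(iii) shows that $\Theta$ is, on $U_1$, a scalar multiple of tensoring by $\det\cN$. If $r=3$, the Stokes filtration of $Z$ is trivial and there is nothing to check.

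Thus the Stokes filtration of $\tX$ refines Orlov's filtration. It induces the Stokes filtration of $X$ on $K(X)$, and that of $Z$, up to a twist by a line bundle over $k$, on each copy of $K(Z)$. Since $Z$ is good, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:stokes}]
By weak factorization over $k$ \cite{AKMW}, $X$ is joined to $\bP^3$ by blowups and blowdowns with smooth centers, through smooth projective threefolds. By Lemma~\ref{lemm:base} and Proposition~\ref{prop:blowup}, $X$ is good, and its pieces occur among those of $\bP^3$ and of the centers.

The piece $K(Z)$ of a curve determines the number of its components and their genus $g$, because $\chi(v,v)$ is $1-g$ times the sum of the squares of the ranks of $v$. A blowup along $Z$ adds this piece to $\At$, and it adds the Jacobians of the components to the intermediate Jacobian. The last assertion follows from unique factorization of principally polarized abelian varieties.
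\end{proof}

\begin{coro}\label{coro:vertical}
Let $X$ be a rational threefold and let $\pi$ be as in Lemma~\ref{lemm:domain}. Let $\star_\pi$ be the small quantum product that counts only curves contracted by $\pi$, each with weight one. Then every generalized eigenspace of $c_1\star_\pi$ is a permutation representation of $G$.
\end{coro}
\begin{proof}
By Lemma~\ref{lemm:domain}, $c_1\star_\pi$ is a limit of operators $\Eu\star_\tau$ with $\tau\in\cM_X^\circ$. So each generalized eigenspace is isomorphic to a sum of pieces.
\end{proof}

\section{Some irrational threefolds}\label{sect:irrational}

We keep $k\subset\bC$.

\begin{prop}\label{prop:trace}
Let $X$ be a smooth projective threefold and $\ell$ a prime, and suppose $h^{1,2}(X)\equiv1\pmod\ell$. If some $\sigma\in G$ acts on $\Pic\bar X$ with $\ell$-power order and trace zero, then $X$ is irrational.
\end{prop}
\begin{proof}
Suppose $X$ is rational. Then $\sigma$ has trace $2$ on $K(X)$. This trace is the number of fixed basis vectors in the pieces of point type, plus twice the number of fixed components in the pieces of curve type. Modulo $\ell$, the sum of the genera of the fixed components is $h^{1,2}(X)\equiv1$. So there is exactly one fixed component, its genus is $g\equiv1$, and no basis vector is fixed.

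Therefore $[\cO_X]=c+w$, where $c$ comes from that component and $w$ is a combination of sums of orbits of length divisible by $\ell$. Such sums pair to zero modulo $\ell$ with invariant classes. This gives $1=\chi(\cO_X,\cO_X)\equiv\chi(c,c)\equiv0$, a contradiction.
\end{proof}

\begin{coro}\label{coro:quadric}
Let $S\subset\bP^3$ be a smooth quadric whose rulings are exchanged by $G$. Let $g$ be a quadratic form cutting out a smooth curve on $S$, and let $a\in k$ be a nonsquare. Then the conic bundle $u^2-av^2=gw^2$ over $S$ is irrational.
\end{coro}
\begin{proof}
Over $\bar k$ it is the blowup of a $\bP^1$-bundle along a curve of genus one, so $h^{1,2}=1$. The two rulings and the two sections with $w=0$ form a basis of $H^2$. A group is not the union of two proper subgroups, so some $\sigma$ exchanges both pairs. Apply Proposition~\ref{prop:trace} with $\ell=2$.
\end{proof}

\begin{prop}\label{prop:bundle}
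Let $X\to\bP^1$ be a quadric surface bundle whose discriminant is reduced of degree four. Let $f$ be the class of a fiber and $h$ a relative hyperplane class over $k$. If every curve on $X$ over $k$ has even degree against both $f$ and $h$, then $X$ is irrational.
\end{prop}
\begin{proof}
We have $\Pic\bar X=\bZ h\oplus\bZ f$, so $G$ acts trivially on $K=K(X)$. Let $K'\subset K$ be the subgroup where $\ch_0=\ch_1=0$; then $K=K_k+K'$. Intersecting $\ch_2$ with $h$ and $f$ maps $K'$ onto $\bZ^2$, as one sees from a line in a fiber and a section over $\bar k$. By hypothesis it maps $K'\cap K_k$ into $2\bZ^2$. So $K/K_k$ is not cyclic.

Let $B\subset K_k$ be spanned by the exceptional collection $\cO,\cO(f),\cO(h),\cO(h+f)$. By \cite{Kuz} and Tsen's theorem, $K=B^\perp\oplus B$, where $B^\perp$ is the numerical Grothendieck group of the discriminant double cover. That curve has genus one, so $\chi$ is alternating on $B^\perp$, and $h^{1,2}(X)=1$.

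Suppose $X$ is rational. There is exactly one piece of curve type, and its contribution to $K/K_k$ is cyclic. Hence some piece of point type $\bZ v$ meets $K_k$ in $2\bZ v$. Projection to this piece along ${}^\perp v$ is $w\mapsto\chi(w,v)v$, and it preserves $K_k$. So $\chi(B,v)\subset2\bZ$. Since $\chi$ is unimodular on $B$, we get $v\in B^\perp+2B$. Then $\chi(v,v)$ is even, whereas $\chi(v,v)=1$.
\end{proof}

\begin{prop}\label{prop:cubiccurve}
Let $F=0$ be a smooth plane cubic meeting the line $x_0=0$ in three conjugate points, and let $a\in k$ be a nonsquare. Then the conic bundle $u^2-av^2=x_0F$ over $\bP^2$ is irrational.
\end{prop}
\begin{proof}
The elements of $G$ that negate $\sqrt a$ generate $G$, so one of them, $\sigma$, moves one of the three points. Replace $k$ by the fixed field of $\sigma$. If $\sigma$ exchanges two of the points, the conics through those two map $\bP^2$ to a quadric, and Corollary~\ref{coro:quadric} applies.

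Suppose $\sigma$ acts as a $3$-cycle. Let $S$ be the blowup of the three points. Over $S$ we have a smooth model $\pi\colon X\to S$ whose discriminant has two disjoint smooth components. We compute $c_1\star_\pi$; compare \cite[\S3]{CKPZ}. The involution $v\mapsto-v$ splits $H(X)$ as $H^+\oplus H^-$.

The part $H^+$ is free over $H(S)$ with basis $1,c_1$, and $\star_\pi$ is $H(S)$-linear. One fiber passes through a general point, so $c_1\star_\pi c_1\equiv4$ modulo $H^{>0}(S)H^+$. Hence the generalized eigenspace of $-2$ in $H^+$ is isomorphic to $H(S)$, on which $\sigma$ has trace $3$.

Over each component of the discriminant lie two ruled surfaces $D^\pm$, with fibers $\ell^\pm$. The four classes $D^+-D^-$ and $\ell^+-\ell^-$ form a basis of $H^-$, and $\sigma$ negates each. We have $D^\pm\cdot\ell^\pm=-1$ and $D^\pm\cdot\ell^\mp=1$. So the lines $\ell^\pm$ contribute the scalar $-2$ to $c_1\star_\pi$ on $H^-$. Curves of higher degree contribute nothing, since two classes $\ell^+-\ell^-$ can be supported on different fibers. The classical product is nilpotent. So $-2$ is the only eigenvalue on $H^-$.

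The generalized eigenspace of $-2$ in $H(X)$ therefore has trace $3-4<0$. By Corollary~\ref{coro:vertical}, $X$ is irrational.
\end{proof}

We also use a classical obstruction. If $X$ is smooth, projective and rational, then $\Pic\bar X$ is a stably permutation $G$-module \cite[App.~2.A]{CTS}.

\begin{lemm}\label{lemm:picard}
A smooth projective $X$ is irrational in either of the following cases:
\begin{enumerate}
\item[(i)] some $\sigma\in G$ acts on $\Pic\bar X$ with prime power order and negative trace;
\item[(ii)] $\Pic\bar X=\bZ[I]/\bZ\rho$ for a finite $G$-set $I$ and a primitive invariant vector $\rho$ whose coefficients have even sum over each orbit.
\end{enumerate}
\end{lemm}
\begin{proof}
By the Krull--Schmidt theorem, a stably permutation module for an $\ell$-group becomes a permutation module over $\bZ_\ell$. This gives (i). In (ii), the sequence $0\to(\Pic\bar X)^\vee\to\bZ[I]\to\bZ\to0$ is not surjective on invariants, so $H^1(G,(\Pic\bar X)^\vee)\ne0$.
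\end{proof}

\section{Cubic threefolds containing a plane}\label{sect:plane}

\subsection{The pencil of quadrics}

\begin{prop}\label{prop:plane}
Suppose $Y$ is rational over $k\subset\bC$ and contains a plane $P$ over $k$. Then \textup{(a)} or \textup{(b)} holds, or $\bar Y$ is the Segre cubic.
\end{prop}

Assume that (a) and (b) fail. Write $P=\{x_0=x_1=0\}$ and $Y=\{x_0Q_0+x_1Q_1=0\}$, and put
\[
V=\{Q_0-x_1x_5=Q_1+x_0x_5=0\}\subset\bP^5 .
\]
The point $o=(0:\dots:0:1)$ is smooth on $V$, with tangent space $T_o=\{x_0=x_1=0\}$. Projection from $o$ identifies $V\setminus T_o$ with $Y\setminus P$, and it maps the other points of $V\cap T_o$ to singular points of $Y$. So $V$ is geometrically integral and birational to $Y$.

Call a $k$-member of the pencil of quadrics \emph{split} if it has rank $3$, or rank $4$ and square discriminant. Since it contains $o$ outside its vertex, a split member is swept out by a pencil of $3$-spaces over $k$. This defines a map $V\dashrightarrow\bP^1$ whose fibers are quadric surfaces.

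\begin{lemm}\label{lemm:pencil}
\begin{enumerate}
\item[(i)] $V$ has no singular $k$-point and no $k$-line.
\item[(ii)] The pencil is regular and is diagonalizable over $\bar k$.
\item[(iii)] Every curve on $V$ over $k$ has even degree.
\item[(iv)] The generic fiber of the map defined by a split member has no smooth rational point.
\end{enumerate}
\end{lemm}
\begin{proof}
The only $k$-point of $V\cap T_o$ is $o$. So a singular $k$-point of $V$ would give (a), and a $k$-line would miss $T_o$ and give (b). This proves (i).

Let $B_0,B_1$ be bilinear forms spanning the pencil. If every member is singular, there is a nonzero polynomial vector $v(t)$ with $(B_0+tB_1)v(t)=0$. Evaluating on $v(s)$ and $v(t)$ shows that $v(t)$ is isotropic for both forms, so it gives a singular $k$-point. Hence we may assume $B_0$ is nondegenerate. If the nilpotent part of $B_0^{-1}B_1$ is nonzero, the image of its last nonzero power is totally isotropic for both forms. That image contains a $k$-line of $V$ or is a singular $k$-point. This proves (ii).

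By Amer's theorem \cite{Amer}, $V$ has a $k$-line as soon as the generic member has a line over $k(t)$. A smooth quadric fourfold with a curve of odd degree contains a line \cite[Cor.~72.6]{EKM}. This proves (iii).

For (iv), let $\Lambda$ be the $3$-space through $o$ in the opposite ruling of the member, or in its only ruling if the rank is $3$. The map is projection from $\Lambda$. The image of $\Lambda$ in $\bP^4$ is a $k$-plane $P'\subset Y$, and the map corresponds to projection of $Y$ from $P'$. So a smooth rational point on its generic fiber gives a rational point on the generic quadric surface residual to $P'$. The form defining that surface is the hyperbolic reduction at $o$ of the generic member of the pencil attached to $(Y,P')$. By Amer's theorem, this contradicts (i) applied to $P'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plane}]
As $V$ is integral, every member has rank at least three, so the eigenspaces of the pencil have dimension at most three. We go through the partitions of $6$ given by these dimensions.

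\emph{Type $(1^6)$.} Here $V$ is smooth and has no $k$-line, so it is irrational by \cite[Thm.~4.7]{BW2}.

\emph{Type $(3,3)$.} The two components of $o$ span a $k$-line in $V$, a contradiction.

\emph{Type $(3,2,1)$.} Write $V=\{q(x)=w^2,\ q'(y)=w^2\}$ with $q$ ternary and $q'$ binary. Both forms are anisotropic by Lemma~\ref{lemm:pencil}(i), so $o=(x^\circ:y^\circ:1)$. The split member $q'(y)=w^2$ defines a fibration with the section $x=wx^\circ$. This contradicts Lemma~\ref{lemm:pencil}(iv).

\emph{Type $(3,1^3)$ or $(2,1^4)$.} Write $V=\{q(x)=g(y),\ b(y)=0\}$, where $x$ ranges over the largest eigenspace. The form $q$ is anisotropic, and $g$ and $b$ meet transversally. If $b$ is not split, it has rank four, and $V$ is irrational by Corollary~\ref{coro:quadric}. If $b$ is split, the graph of $V\dashrightarrow\bP^1$ is a quadric surface bundle. Its discriminant is the branch locus of $\{g=b=0\}\to\bP^1$ in rank four, and is the scheme $\{g=b=0\}$ in rank three. In both cases it is reduced of degree four. By Lemma~\ref{lemm:pencil}(iii) and (iv) and Springer's theorem, Proposition~\ref{prop:bundle} applies. So $V$ is irrational.

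\emph{Type $(2,2,1,1)$.} Let $k'$ be the field of definition of the two double eigenvalues. Over $k'$, write
\[
V=\{q_1(x)=g_1(w),\ q_2(y)=g_2(w)\}
\]
with binary forms, where $g_1g_2$ has no multiple root. The forms $q_i$ are anisotropic over $k'$. Otherwise $V$ would have a node over $k'$, which would either be a $k$-point or span a $k$-line in $V$ with its conjugate.

Neither of the two displayed quadrics is split over $k'$. Indeed, suppose the second is. If $k'\neq k$, a $3$-space through $o$ in that quadric meets its conjugate in at least a $k$-line of $V$. If $k'=k$, write $o=(x^\circ:y^\circ:w^\circ)$. The conic $\{(ux^\circ:y:uw^\circ): q_2(y)=u^2g_2(w^\circ)\}$ maps isomorphically to a smooth plane section of $\{q_2=g_2\}\subset\bP^3$. It is therefore a section of the fibration, contrary to Lemma~\ref{lemm:pencil}(iv).

Let $X$ be the blowup of the four nodes. Over $\bar k$, we may take $q_1=x_0x_1$ and $q_2=y_0y_1$. The locus $x_0y_0\neq0$ in $V$ is the complement of two planes in $\bP^3$, and its boundary has four components. So $\Cl\bar V$ has rank three and is generated by the pencils $A_i^\pm$ coming from the rulings of the two quadrics. Let $E_i^\pm$ be the exceptional divisors over the nodes on the vertex of the $i$th quadric. Then $\Pic\bar X$ is generated by these eight classes, with the single relation
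\[
A_1^++A_1^-+E_1^++E_1^-=A_2^++A_2^-+E_2^++E_2^- .
\]
Over $k'$ every orbit has length two, so $X$ is irrational by Lemma~\ref{lemm:picard}(ii).

\emph{Type $(2,2,2)$.} In suitable coordinates over $\bar k$, $V=\{y_0y_1=y_2y_3=y_4y_5\}$. If a coordinate of $o$ vanishes, the components of $o$ span a $k$-line or a $k$-plane in $V$, which is impossible. So we may take $o=(1:\dots:1)$. The six nodes of $V$ and the four lines through $o$ give ten isolated singular points of $Y$. Hence $\bar Y$ is the Segre cubic.
\end{proof}

\subsection{The Segre cubic}

The blowup of the Segre cubic at its nodes is $\overline M_{0,6}$, and its automorphism group is $\mathfrak S_6$. Its planes $P_{ij}$ correspond to pairs of markings, and its nodes to partitions of the markings into two triples. Each marking presents it as an image of $\bP^3$ as in (f). A form of the cubic is given by a homomorphism from $G$ to $\mathfrak S_6$, whose image we call $\Gamma$. The next statement is essentially contained in \cite{Kun} and \cite{CTZSegre}; we include a proof.

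\begin{prop}\label{prop:segre}
A rational form $Y$ of the Segre cubic satisfies \textup{(a)}, \textup{(b)} or \textup{(f)}.
\end{prop}
\begin{proof}
If $\Gamma$ fixes a marking, then $Y$ is the image of a Severi--Brauer threefold with a subscheme of degree five, and (f) holds. If $\Gamma$ is conjugate to $\langle(12)(34),(56)\rangle$, then (b) holds: the line through the nodes $135|246$ and $136|245$ lies in $P_{13}$, and it misses the single point $P_{12}\cap P_{13}$.

Suppose $\Gamma$ is of neither kind and fixes no node. We claim that it contains a conjugate of $U=\langle(12)(56),(34)(56)\rangle$, or of $W\times\langle(56)\rangle$ with $W\subset\mathfrak S_4$ transitive of order four. If the orbits on the markings are $2+2+2$, this is immediate. If $\Gamma$ is transitive, it has no blocks of size three. By the list of transitive groups of degree six, it then contains the transitive $\mathfrak A_4$, which contains $U$.

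If the orbits are $4+2$ and $(56)\in\Gamma$, we get a group of the second kind. Otherwise $\Gamma$ is the graph of a nontrivial character of a transitive subgroup of $\mathfrak S_4$. If the character is nontrivial on a transposition, then $\Gamma$ contains a conjugate of $U$. If not, its kernel has two orbits on $\{1,2,3,4\}$, and $\Gamma$ fixes a node. This proves the claim.

After extending $k$, we may assume that $\Gamma$ is one of these subgroups. Send the markings $5$ and $6$ to $0$ and $\infty$. Then $Y$ becomes birational to the torus with character lattice $M=\{m\in\bZ^4:\sum m_i=0\}$, on which $(56)$ acts by $-1$. For $U$, the orbit of $e_1-e_3$ generates $M$ and sums to zero. So the torus is the norm one torus of a biquadratic extension, which is irrational \cite{Vos}.

For $W\times\langle(56)\rangle$, let $X$ be the permutohedral compactification. Since $(56)$ acts freely on the rays of its fan,
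\[
\widehat H^0(\langle(56)\rangle,\Pic\bar X)\cong H^1(\langle(56)\rangle,M)\cong M/2M .
\]
This is the augmentation ideal of $\bF_2[W]$, which is indecomposable of dimension three. By Krull--Schmidt it is not a stably permutation $\bF_2[W]$-module. Hence $\Pic\bar X$ is not stably permutation, and $Y$ is irrational.
\end{proof}

\section{The remaining cubic threefolds}\label{sect:rest}

In this section $Y$ is rational over $k\subset\bC$, has no singular $k$-point, and contains no plane over $k$. It is singular by \cite{CG}, and its smooth $k$-points are dense.

\subsection{Nonisolated singularities}

\begin{prop}\label{prop:nonisolated}
If the singularities of $Y$ are not isolated, then \textup{(e)} holds.
\end{prop}
\begin{proof}
The singular locus has dimension one. Its one-dimensional part $C$ has degree at most four, since a normal cubic surface has at most four singular points. The curve $C$ is not planar, since otherwise we would get a singular $k$-line or a $k$-plane in $Y$. For the same reason its planar components have degree at most two.

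The secants of $C$ lie in $Y$, so they cannot fill a hyperplane or a quadric. This excludes skew lines, a conic with a line outside its plane, two conics spanning a $3$-space, and an irreducible curve spanning a $3$-space. Concurrent lines would give a singular $k$-point, and so would two conics whose planes meet in a point. So $C$ is geometrically a rational normal quartic, and $Y$ is its secant variety. Then $C$ is a conic embedded by $\omega_C^{-2}$, that is, a hyperplane section of the Veronese surface over $k$. So $Y$ is a hyperplane section of the symmetric determinant.
\end{proof}

From now on the singular set $\Sigma\subset Y(\bar k)$ is finite.

\subsection{Cubics without planes}

\begin{prop}\label{prop:noplanes}
If $\bar Y$ contains no plane, then \textup{(c)}, \textup{(d)} or \textup{(e)} holds.
\end{prop}
\begin{proof}
A plane cubic cannot be singular at four points in general position, nor a cubic surface at five. So $\Sigma$ is in linearly general position. Also, every hyperplane section of $\bar Y$ is integral, so $\bar Y$ contains no surface of degree less than three.

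Choose two conjugate points of $\Sigma$ as coordinate points. The equation of $\bar Y$ becomes
\[
x_1x_2l+x_1q_1+x_2q_2+f=0,\qquad l,q_i,f\in\bar k[x_3,x_4,x_5],\quad l\ne0 .
\]
Put $\Delta=q_1q_2-lf$. The open set $l\neq0$ is isomorphic to $\{uv=\Delta\}$. The other points of $\Sigma$ lie in it, since otherwise $\bar Y$ would contain a plane. They correspond to the singular points of the quartic $\Delta=0$ off the line $l=0$.

The quartic contains no line. A line other than $l=0$ would give a reducible hyperplane section. If $l$ divided $\Delta$, it would divide one $q_i$. It would then divide both, since the tangent cones at the two points have the same rank, and again the section $l=0$ would be reducible. As $\Sigma$ is finite, $\Delta$ is therefore irreducible or a product $\Delta_1\Delta_2$ of two distinct smooth conics. Correspondingly $|\Sigma|\le5$ or $|\Sigma|\le6$. If $h$ is the hyperplane class, then $\Cl\bar Y/\bZ h\cong\Cl\{uv=\Delta\}$ is $0$ in the first case and $\bZ$ in the second.

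\emph{Two conics.} The quadric $\Delta_1=0$ cuts out two surfaces $S$ and $S'$ of degree three, each generating $\Cl\bar Y/\bZ h$. So $G$ fixes or exchanges their classes. If it fixes them, the class of $S$ contains a divisor over $k$, because $Y$ has a smooth $k$-point. This divisor is an integral cubic surface spanning $\bP^4$. Its ideal is generated by the maximal minors of a $2\times3$ matrix of linear forms over $k$, by the Hilbert--Burch theorem. This gives (e).

Suppose $G$ exchanges the classes. By the previous paragraph, $Y$ is determinantal over a quadratic extension. It therefore contains a line over that extension, and so a $k$-curve of degree at most two. If $\Sigma$ has an orbit of length three or five, we get (c) or (d). Otherwise all orbits are even. Let $X$ be a resolution that is an isomorphism over the smooth locus. Then $\Pic\bar X$ is generated by $h$, the exceptional divisors, and the strict transforms of general members of $|S|$ and $|S'|$. There is one relation, $S+S'-2h+\sum m_EE=0$. Lemma~\ref{lemm:picard}(ii) gives a contradiction.

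\emph{Irreducible quartic.} If $|\Sigma|=5$, then (d) holds.

If $|\Sigma|$ is $2$ or $4$, some $\sigma\in G$ acts on $\Sigma$ as an involution without fixed points. Replace $k$ by its fixed field, and take the two chosen points to be exchanged by $\sigma$. Then $Y$ is birational to $u^2-av^2=\Delta$ with $a$ a nonsquare. The quartic has no singular $k$-point off $l=0$. It has none on $l=0$ either: the conjugate forms $q_1,q_2$ would both vanish there, hence so would $f$, and $Y$ would contain a plane. Three conjugate singular points would lie off $l=0$ and give $|\Sigma|=5$. So the quartic is smooth, or it has exactly two conjugate nodes or cusps. In the first case $Y$ is irrational by \cite[\S3.3]{BW1}, since a smooth plane quartic is not hyperelliptic. In the second, the conics through the two points map the quartic to a smooth quadric section of a quadric with conjugate rulings, and Corollary~\ref{coro:quadric} applies. Both cases are thus impossible.

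If $|\Sigma|=3$, use the notation of Section~\ref{sect:triple}. We claim that $D$ is separable. At a multiple root of degree at most two over $k$, the field $A$ remains a field, so all or none of the $q_i$ vanish. If all do, the fiber is a union of planes. If none do, $Y$ has a fourth singular point. A multiple root of degree three would make $D$ a square over $\bar k$. Then $T$ would have Picard rank four over $\bar k(\bP^1)$, while its boundary at infinity has three components. This contradicts $\Cl\bar Y=\bZ h$, and the claim follows.

Homogenize \eqref{eq:triple} in each $x_i$ separately. This gives a projective model $X$ over $k$, inside a $(\bP^1)^3$-bundle over $\bP^1$ twisted by $A$. The equation is linear in $x_1$. So $\bar X$ is the blowup of a $(\bP^1)^2$-bundle along a curve, which is a double cover of $\bP^1$ with discriminant $D$. Hence $X$ is smooth, and its intermediate Jacobian is the Jacobian of a curve of genus two.

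By Theorem~\ref{theo:stokes}, the only piece of curve type comes from a curve of genus two, which has a zero-cycle of degree two. It follows that $K(X)^G/K_k(X)$ is killed by $2$. Now $\Pic\bar X$ has a basis consisting of the fiber class and three conjugate divisors at infinity. The curve class dual to the fiber class is integral and $G$-invariant. So twice this class is represented by a cycle over $k$, and $T$ has a zero-cycle of degree two. By Lemma~\ref{lemm:triple}, (c) holds.
\end{proof}

\subsection{Cubics with conjugate planes}

A general hyperplane section of $\bar Y$ through a singular point is normal and not a cone, so it has Du Val singularities. Hence $\bar Y$ is terminal. We use Prokhorov's classification of del Pezzo threefolds \cite[Thm.~1.7]{Pro}. Restriction embeds $\Cl\bar Y$ in the Picard group of a general hyperplane section, and the planes correspond to the lines orthogonal to a root subsystem of $E_6$. If there is a plane, then the pair consisting of the number of planes and the rank of $\Cl\bar Y$ is one of
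\[
(1,2),\quad(2,3),\quad(3,3),\quad(5,4),\quad(9,5),\quad(15,6).
\]
The corresponding subsystems are $D_5,A_4,D_4,A_3,A_2,A_1$, and the last case is the Segre cubic.

\begin{prop}\label{prop:planes}
If $\bar Y$ contains a plane and is not the Segre cubic, then \textup{(c)} holds.
\end{prop}
\begin{proof}
With one or five planes, there is a distinguished plane, which is defined over $k$. With two planes, they meet in a single point, which is a singular $k$-point. So there are three or nine planes.

\emph{Three planes.} They form a hyperplane section $x_0=0$, they span $\Cl\bar Y$ rationally, and $G$ permutes them transitively. We derive a contradiction.

Suppose they share a line. The singular points on that line are two conjugate points, so after completing squares $Y$ has an equation
\[
x_0(x_3^2-ax_4^2)=F(x_0,x_1,x_2)
\]
with $a$ a nonsquare. The cubic $F$ contains no line, since there are no further planes. So it is smooth, as its unique singular point would give (a). This contradicts Proposition~\ref{prop:cubiccurve}.

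Otherwise $\bar Y=\{x_0Q=x_1x_2x_3\}$. We claim that $\Sigma$ lies in $x_0=0$. Project from the plane $x_0=x_1=0$. The discriminant of this quadric fibration is a nonzero sextic, because $\Sigma$ is finite and $Y$ is not a cone. It has a multiple root at the fiber $x_0=0$, and all other fibers are irreducible. Each point of $\Sigma$ off $x_0=0$ gives a further multiple root. Two such points would make the discriminant a square. The generic fiber would then have Picard rank two over $\bar k(\bP^1)$, and $\Cl\bar Y$ would have rank at least four. A single such point would be rational. This proves the claim.

So $\Sigma$ lies on the pairwise intersections of the planes, and it avoids their common point, which is rational. Let $X$ be a resolution that is an isomorphism over the smooth locus. Choose $\sigma\in G$ that permutes the planes cyclically and acts with $3$-power order on $\Sigma$ and on $\Pic\bar X$. It fixes no point of $\Sigma$, so it has trace zero on $\Pic\bar X$. In particular $3$ divides $b_2(X)$. Let $\mu_y$ be the Milnor number of $y\in\Sigma$ and $E_y$ the fiber of $X$ over it. The topological Euler characteristic of $X$ is
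\[
2+2b_2(X)-2h^{1,2}(X)=-6+\sum_{y\in\Sigma}\bigl(\mu_y+\chi_{\rm top}(E_y)-1\bigr).
\]
Conjugate points contribute equally to the sum, so $h^{1,2}(X)\equiv1\pmod3$. This contradicts Proposition~\ref{prop:trace}.

\emph{Nine planes.} They form a $3\times3$ grid whose rows and columns are hyperplane sections. So
\[
\bar Y=\bigl\{x_1x_2x_3=y_1y_2y_3,\ \textstyle\sum a_ix_i=\sum b_jy_j\bigr\}\subset\bP^5,
\]
with planes $P_{ij}=\{x_i=y_j=0\}$. Let $\Gamma\subset\mathfrak S_3\wr\mathfrak S_2$ be the image of $G$ acting on the grid. The line on which only $x_i$ and $y_j$ are nonzero is singular on the cubic fourfold, so it meets $\bar Y$ in a single point $z_{ij}$. We may therefore assume that all $a_i$ are nonzero. Any other singular point has $x_i$ proportional to $1/a_i$ and $y_j$ proportional to $1/b_j$. It would be unique, hence rational. So $\Sigma=\{z_{ij}\}$.

Let $m$ be the number of vanishing $b_j$. The point $z_{ij}$ is independent of $i$ exactly when $b_j=0$. If $m=1$, this gives a singular $k$-point. If $m=2$, there is a stable pair of singular points, which spans a $k$-line, and there is a stable triple. So (c) holds.

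Let $m$ be $0$ or $3$, and let $\Gamma_3=\Gamma\cap(\bZ/3)^2$, the normal Sylow $3$-subgroup of $\Gamma$. It is nontrivial, since a $2$-group would fix a plane. The representation $\Cl\bar Y\otimes\bC$ is the sum of a trivial line and the tensor product of the two standard representations of $\mathfrak S_3$. So an element that cycles the $y_j$ and fixes the $x_i$ has trace $-1$ on it. Such an element fixes no singular point. A lift of it of $3$-power order then has trace $-1$ on the Picard group of a resolution. By Lemma~\ref{lemm:picard}(i), $\Gamma$ contains no such element. Nor does it contain an element that cycles the $x_i$ and fixes the $y_j$. For $m=0$ this follows by symmetry. For $m=3$, such an element would generate $\Gamma_3$, and $\Gamma$ would act on the three singular points through a $2$-group.

After relabeling, $\Gamma_3$ therefore cycles the $x_i$ and the $y_j$ simultaneously. The $2$-group $\Gamma/\Gamma_3$ fixes one of the three $\Gamma_3$-orbits in the grid, say the diagonal. Then the $z_{ii}$ form a singular point of degree $3$. For a general $k$-point of $Y$, the three hyperplanes spanned by it and the planes $P_{ii}$ have equations $x_i=c_iy_i$, with $c_1c_2c_3=1$. Their intersection is defined over $k$, lies in $Y$, and contains a line. So (c) holds.
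\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Sufficiency is Proposition~\ref{prop:sufficient}. If $Y$ is rational, then it descends, together with its rational parametrization, to a finitely generated subfield of $k$. That subfield embeds in $\bC$. The property that one of (a)--(f) holds is preserved by field extension, so we may assume $k\subset\bC$.

Suppose (a) fails. Proposition~\ref{prop:segre} treats forms of the Segre cubic, and Proposition~\ref{prop:plane} treats the other cubics containing a $k$-plane. Propositions~\ref{prop:nonisolated}, \ref{prop:noplanes} and~\ref{prop:planes} treat the rest.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:real}]
Over $\bR$, condition (c) cannot occur, and (d) implies (a). In case (f), two of the five points span a real line, which is contracted to a real node.

For the second statement we may again assume $k\subset\bC$. The cubic $v\,q(x,y,z)=f(u,v)$ contains the plane $P=\{u=v=0\}$. Its singular locus is the conic $q=0$ in $P$, which has no $k$-point. So (a) fails, and the cubic is not the Segre cubic. Another $k$-plane would either meet $P$ in a singular $k$-point or be a component of a quadric residual to $P$, and neither is possible. A line disjoint from $P$ would force $v$ to divide $f(u,v)$. So (b) fails, and Proposition~\ref{prop:plane} applies.
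\end{proof}

\end{document}
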